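\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,cite}
\usepackage[pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lip}{{\rm lip}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\DC}{{\sf DC}}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathscr D}
\newcommand{\K}{\mathscr K}
\newcommand{\probq}{\mathscr P_q(X)}
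\newcommand{\ggamma}{\boldsymbol\gamma}
\newcommand{\ppi}{\boldsymbol\pi}
\newcommand{\eeta}{\boldsymbol\eta}
\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}{\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\dashint{\Xint-}

\title{Displacement convexity on doubling spaces\\ with a Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Non-negative Ricci curvature in the sense of Lott-Villani implies volume doubling and a Poincar\'e inequality. We prove a converse: a complete metric measure space is doubling and supports a $2$-Poincar\'e inequality if and only if the convexity inequalities of Lott-Villani hold, with no error term, along curves whose $W_2$-speed is at most a fixed multiple of the distance between their endpoints. For $N>2$ the dimension parameter is exactly the exponent of volume growth, and the analogous result holds for every Poincar\'e exponent $p\in(1,\infty)$. In particular, displacement convexity in this form characterizes the parabolic Harnack inequality, and it holds on every non-commutative Carnot group with $N$ equal to the homogeneous dimension.
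\end{abstract}

\tableofcontents

\section{Introduction}

It was discovered by McCann \cite{McCann97} that on $\R^N$ the internal energy
\[
\U(\mu)=\int U(\rho)\,\d\mm,\qquad \mu=\rho\mm,
\]
where $\mm$ is the Lebesgue measure, is convex along geodesics of the transportation distance $W_2$ as soon as $U$ belongs to a certain class $\DC_N$ of convex functions. Lott-Villani \cite{LV09} and, in a closely related form, Sturm \cite{Sturm06} turned this property into a definition. A metric measure space $(X,\sfd,\mm)$ has non-negative Ricci curvature and dimension at most $N$ when any two probability measures $\mu_0,\mu_1$ are joined by a $W_2$-geodesic with
\begin{equation}\label{eq:convintro}
\U(\mu_t)\leq(1-t)\,\U(\mu_0)+t\,\U(\mu_1),\qquad\forall t\in[0,1],\ U\in\DC_N.
\end{equation}
Such spaces are doubling and support a Poincar\'e inequality \cite{LV09,LV07,Rajala12}. These two properties are the basis of first order analysis on metric spaces \cite{Cheeger99,HKST15}, and on manifolds they are equivalent to the parabolic Harnack inequality \cite{Grigoryan91,SaloffCoste92}.

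The problem we address is the converse one: how much of \eqref{eq:convintro} follows from doubling and Poincar\'e alone, and does what follows characterize them? One might expect very little, because doubling and Poincar\'e are insensitive to bounded perturbations of $\sfd$ and $\mm$, while \eqref{eq:convintro} is an exact inequality.

The question has mostly been studied for sub-Riemannian spaces, following Villani's proposal of a synthetic theory which includes them (see the introduction of \cite{BMR26}). Convexity along geodesics fails already on the Heisenberg group \cite{Juillet09}. The known substitutes along geodesics weaken the inequality: Balogh-Krist\'aly-Sipos \cite{BKS18} and Barilari-Mondino-Rizzi \cite{BMR26} change the distortion coefficients, while E.~Milman \cite{Milman21} allows a multiplicative constant. Their verification depends on the structure of the geodesics, and some restriction is unavoidable, since even the measure contraction property fails on the Engel group \cite{BorzaRizzi25} and on some compact structures of step two \cite{RizziZhang26}. On general Carnot groups, Stefani \cite{Stefani22} obtained from the heat flow a convexity inequality for the entropy with error terms. On the other side, Poincar\'e inequalities have been characterized by the existence of rich families of curves \cite{Keith03,ErikssonBique19}, but these conditions do not involve convexity.

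\bigskip

Here we leave \eqref{eq:convintro} untouched and only relax the requirement on the curve, asking that
\begin{equation}\label{eq:speedintro}
W_2(\mu_s,\mu_t)\leq\Lambda|s-t|\,W_2(\mu_0,\mu_1),\qquad\forall s,t\in[0,1],
\end{equation}
for a constant $\Lambda\geq1$ independent of $\mu_0,\mu_1$. We show that for every $N>2$:
\begin{itemize}
\item[i)] If the space supports a $2$-Poincar\'e inequality and $\mm(B_R(x))\leq C(R/r)^N\mm(B_r(x))$ for all $x$ and $r<R$, then for some $\Lambda$ any two measures are joined by a curve satisfying \eqref{eq:convintro} and \eqref{eq:speedintro}.
\item[ii)] Conversely, the existence of such curves implies the $2$-Poincar\'e inequality and the volume bound with the same $N$.
\end{itemize}
The same is true for the $p$-Poincar\'e inequality and the distance $W_q$, where $p,q\in(1,\infty)$ are conjugate and $N>p$. See Theorem \ref{thm:main}. We make no assumption on geodesics, which may branch or not exist at all. As far as we know, $(i)$ is new even for the Heisenberg group. The result concerns the case of curvature parameter zero, and we make no attempt to optimize $\Lambda$.

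\bigskip

Let us describe the proof. Point $(ii)$ is the simpler one and adapts the arguments known for geodesics \cite{LV09,Rajala12}. For $(i)$, observe that all the energies are convex along the segment $(1-t)\mu_0+t\mu_1$, the trouble being that this segment typically has infinite length. Its speed is finite if it solves a continuity equation, in the sense that
\begin{equation}\label{eq:contintro}
\Big|\frac{\d}{\d t}\int f\,\d\mu_t\Big|\leq A\,\|\lip(f)\|_{L^2(\mu_t)}
\end{equation}
for every bounded Lipschitz $f$. This criterion is due to Gigli-Han \cite{GigliHan15} and rests on a duality argument of Kuwada \cite{GKO13}. To exploit it, we construct a measure $\sigma$ close to $\mu_0,\mu_1$ which is spread enough to carry the whole flux from $\mu_0$ to $\mu_1$, and all of whose energies are at most those of $\frac12(\mu_0+\mu_1)$. After mixing $\mu_0$ and $\mu_1$ with a small multiple of $\sigma$, the bound \eqref{eq:contintro} holds. The mixing leaves two short gaps, which are filled recursively. The outcome is a curve of controlled length along which no energy exceeds the larger of its two boundary values (Proposition \ref{prop:connect}).

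This is not yet convexity, which forces the energy to decrease at a definite rate as we leave the higher endpoint. Such a rate follows from an inequality of HWI type \cite{OttoVillani00}, valid up to a constant (Proposition \ref{prop:hwi}). This is the only place where $N$ matters. The constant is then absorbed by moving faster, and the minimax theorem provides a single motion which works for all the energies at once (Proposition \ref{prop:leave}).

We end the paper with the applications to the Harnack inequality and to sub-Riemannian spaces.

\section{Preliminaries}

\subsection{Metric spaces and optimal transport}

Throughout, $(X,\sfd)$ is complete and separable, $B_r(x)$ is the open ball, and $p,q\in(1,\infty)$ satisfy $\frac1p+\frac1q=1$. A Borel function $g\geq0$ is an \emph{upper gradient} of $f:X\to\R$ if $|f(\gamma_1)-f(\gamma_0)|\leq\int_0^1g(\gamma_t)|\dot\gamma_t|\,\d t$ for every absolutely continuous curve $\gamma$. For $f$ Lipschitz we put
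\[
\lip(f)(x):=\varlimsup_{y\to x}\frac{|f(x)-f(y)|}{\sfd(x,y)},\qquad |D^-f|(x):=\varlimsup_{y\to x}\frac{(f(x)-f(y))_+}{\sfd(x,y)},
\]
both being $0$ at isolated points. Taking difference quotients on the side where $f\circ\gamma$ decreases, we see that $|(f\circ\gamma)'|\leq|D^-f|(\gamma)|\dot\gamma|$ a.e. Moreover $(f\circ\gamma)'=0$ a.e.\ on each level set of $f\circ\gamma$. Hence $\lip(f)$ is an upper gradient of $f$, and for $\alpha\leq\beta$
\begin{equation}\label{eq:trunc}
|D^-f|\,\chi_{\{\alpha<f<\beta\}}\quad\text{is an upper gradient of}\quad\min\{\max\{f,\alpha\},\beta\}.
\end{equation}

We denote by $\probq$ the space of Borel probability measures with finite $q$-th moment and by $W_q$ the transportation distance with cost $\sfd^q$; see \cite{Villani09}. The space $(\probq,W_q)$ is complete, and $W_q^q$ is convex and lower semicontinuous for the weak convergence in duality with $C_b(X)$. If $X$ is proper, closed $W_q$-balls are weakly compact. Convexity of sets and of functionals of measures always refers to the linear structure.

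We shall use the superposition principle of Lisini \cite{Lisini07}: if $(\mu_t)_{t\in[0,1]}$ is $A$-Lipschitz for $W_q$, there is a probability measure $\ppi$ concentrated on absolutely continuous curves such that $\gamma_t$ has law $\mu_t$ for every $t$ and $\iint_0^1|\dot\gamma_t|^q\,\d t\,\d\ppi\leq A^q$.

\subsection{Metric measure spaces and Poincar\'e inequalities}

In a metric measure space $(X,\sfd,\mm)$, the Borel measure $\mm$ is always assumed to be positive and finite on balls. The space satisfies $({\rm V}_N)$ if for some $C_V$
\[
\mm(B_R(x))\leq C_V(R/r)^N\,\mm(B_r(x)),\qquad\forall x\in X,\ 0<r\leq R.
\]
The measure is doubling if and only if this holds for some $N$, and in this case $X$ is proper. For $g\geq0$ and $\ell\geq1$ we write
\[
A_\ell g(x,r):=\Big(\dashint_{B_r(x)}g^\ell\,\d\mm\Big)^{1/\ell},\qquad M_\ell g(x):=\sup_{r>0}A_\ell g(x,r).
\]
On a doubling space $M_\ell$ is bounded on $L^{\ell'}(\mm)$ for every $\ell'>\ell$, by the maximal theorem \cite[Section 3.5]{HKST15}, and
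\begin{equation}\label{eq:offcenter}
A_\ell g(x,r)\leq C\,M_\ell g(z)\qquad\text{whenever }\sfd(x,z)\leq r.
\end{equation}

The space satisfies the $p$-Poincar\'e inequality $({\rm P}_p)$ if for some $C_P$ and $\lambda\geq1$
\[
\dashint_{B_r(x)}|f-f_{B_r(x)}|\,\d\mm\leq C_P\,r\,A_pg(x,\lambda r)
\]
for every ball, every Borel $f$ integrable on balls and every upper gradient $g$ of $f$. Here $f_B$ is the mean of $f$ on $B$. We need the following theorem of Keith-Zhong \cite{KeithZhong08}, see also \cite[Chapter 12]{HKST15}.

\begin{theorem}\label{thm:KZ}
A complete doubling space satisfying $({\rm P}_p)$, $p>1$, satisfies $({\rm P}_{p_0})$ for some $p_0\in[1,p)$. The exponent $p_0$ and the new constants depend only on $p$ and on the doubling and Poincar\'e constants.
\end{theorem}

On such a space, if $f$ is continuous with upper gradient $g$ and $x\neq y$, then
\begin{equation}\label{eq:chain}
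|f(x)-f(y)|\leq C\sum_{w\in\{x,y\}}\sum_{j\geq0}R_j\,A_{p_0}g(w,R_j),\qquad R_j:=2^{1-j}\lambda\,\sfd(x,y),
\end{equation}
where $\lambda$ is the dilation constant in $({\rm P}_{p_0})$. Indeed, put $B^j(w):=B_{R_j/\lambda}(w)$. Then $f_{B^j(w)}\to f(w)$, and doubling and $({\rm P}_{p_0})$ bound $|f_{B^{j+1}(w)}-f_{B^j(w)}|$ by $CR_jA_{p_0}g(w,R_j)$. Since $B^1(y)\subset B^0(x)$, they also bound $|f_{B^1(y)}-f_{B^0(x)}|$ by $CR_0A_{p_0}g(x,R_0)$.

\subsection{Hopf-Lax formula and continuity equation}

For $f$ bounded and Lipschitz let $Q_0f:=f$ and
\[
Q_tf(x):=\inf_{y\in X}f(y)+\frac{\sfd^q(x,y)}{q\,t^{q-1}},\qquad t>0.
\]
The map $(t,x)\mapsto Q_tf(x)$ is bounded and Lipschitz, and for every $x$
\begin{equation}\label{eq:HJ}
\partial_tQ_tf(x)+\tfrac1p\,\lip(Q_tf)^p(x)\leq0,\qquad a.e.\ t,
\end{equation}
see \cite[Section 3]{AGS13}. Kantorovich duality says that $\frac1qW_q^q(\nu_0,\nu_1)$ is the supremum of $\int Q_1f\,\d\nu_1-\int f\,\d\nu_0$ among such $f$.

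The next lemma is the version for segments of the criterion in \cite[Theorem 3.5]{GigliHan15}. Its proof is Kuwada's argument \cite{GKO13}, which is very short in this case.

\begin{lemma}\label{le:kuwada}
Let $\nu_0,\nu_1\in\probq$ and $\nu_t:=(1-t)\nu_0+t\nu_1$. Assume that
\[
\Big|\int f\,\d(\nu_1-\nu_0)\Big|\leq A\,\|\lip(f)\|_{L^p(\nu_t)}
\]
for every $t\in[0,1]$ and every bounded Lipschitz $f$. Then $(\nu_t)$ is $A$-Lipschitz for $W_q$.
\end{lemma}
\begin{proof}
Put $G_t:=\|\lip(Q_tf)\|_{L^p(\nu_t)}$. Integrating $\partial_t(tQ_tf)$ against $\d t\,\d\nu_1$ and $\partial_t((1-t)Q_tf)$ against $\d t\,\d\nu_0$, and then using \eqref{eq:HJ}, we get
\[
\begin{split}
\int Q_1f\,\d\nu_1-\int f\,\d\nu_0&=\int_0^1\Big(\int\partial_tQ_tf\,\d\nu_t+\int Q_tf\,\d(\nu_1-\nu_0)\Big)\d t\\
&\leq\int_0^1\Big(-\frac{G_t^p}p+AG_t\Big)\d t\leq\frac{A^q}q.
\end{split}
\]
Thus $W_q(\nu_0,\nu_1)\leq A$. To conclude, notice that the segment from $\nu_s$ to $\nu_t$ satisfies the assumption with $A|s-t|$ in place of $A$.
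\end{proof}

\section{The condition $\CD_q^\Lambda(0,N)$}

\subsection{Some definitions and conventions}\label{se:def}

We call \emph{energy} a continuous convex function $U:[0,\infty)\to\R$ with $U(0)=0$ and $U'(0)>-\infty$. For a probability measure $\mu=\rho\mm+\mu^s$, $\mu^s\perp\mm$, we put
\[
\U(\mu):=\int U(\rho)\,\d\mm+U'(\infty)\,\mu^s(X)\ \in(-\infty,+\infty].
\]
For $N\in(1,\infty)$, $\DC_N$ is the set of energies such that $\psi(u):=u^NU(u^{-N})$ is convex on $(0,\infty)$. These classes decrease as $N$ increases \cite{LV09}. The restriction $U'(0)>-\infty$ only serves to give a meaning to $\U$ on an arbitrary space and is removed in Remark \ref{re:entropy}.

\begin{definition}[The condition $\CD_q^\Lambda(0,N)$]\label{def:cd}
Let $\Lambda\geq1$. We say that $(X,\sfd,\mm)$ satisfies $\CD_q^\Lambda(0,N)$ if any $\mu_0,\mu_1\in\probq$ are joined by a curve $(\mu_t)\subset\probq$ such that
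\begin{align}
\label{eq:speed}W_q(\mu_s,\mu_t)&\leq\Lambda|s-t|\,W_q(\mu_0,\mu_1),&&\forall s,t\in[0,1],\\
\label{eq:conv}\U(\mu_t)&\leq(1-t)\,\U(\mu_0)+t\,\U(\mu_1),&&\forall t\in(0,1),\ U\in\DC_N.
\end{align}
\end{definition}

The case $q=2$, $\Lambda=1$ is the condition of Lott-Villani.

Two families of energies play a special role. The first is given by $(r-a)_+$, $a>0$, whose functional is
\[
\E_a(\mu):=(\mu-a\mm)_+(X)=\sup_\varphi\int\varphi\,\d\mu-a\int\varphi\,\d\mm,
\]
the supremum being among continuous $\varphi:X\to[0,1]$ with bounded support. Any energy satisfies $\U=U'(0)+\int_{(0,\infty)}\E_a\,U''(\d a)$, so that $\U$ is convex and weakly lower semicontinuous. We write
\[
\nu\prec\mu\qquad\text{if}\qquad\E_a(\nu)\leq\E_a(\mu)\quad\forall a>0.
\]
In this case $\U(\nu)\leq\U(\mu)$ for every energy. We denote by $\D$ the set of $\mu\in\probq$ such that $\mu\leq a\mm$, i.e.\ $\E_a(\mu)=0$, for some $a$. If $\nu\in\probq$ and $\nu\prec\mu\in\D$, then $\nu\in\D$.

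The second family is $U_b(r):=(br-r^{1-1/N})_+$, $b>0$. The function $U_b$ belongs to $\DC_N$, is non-decreasing and $b$-Lipschitz, and vanishes exactly on $[0,b^{-N}]$. With the convention that $\rho=\infty$ $\mu^s$-a.e., its functional is
\begin{equation}\label{eq:Ub}
\U_b(\mu)=b-\int\min\{\rho^{-1/N},b\}\,\d\mu.
\end{equation}
If $U\in\DC_N$, then $\psi$ is convex and decreases to $U'(0)$, whence $\U=U'(0)+\int_{(0,\infty)}\U_b\,\psi''(\d b)$. Thus it is enough to check \eqref{eq:conv} for the $U_b$'s. As $\U_b(\mu)$ is continuous in $b$, it is also enough to check it on the convex cone
\[
\mathcal C_N:=\Big\{\int U_b\,\zeta(b)\,\d b\ :\ \zeta\in C_c((0,\infty)),\ \zeta\geq0\Big\}.
\]
We put $N^*:=N/(N-1)$, and notice that $N>p$ is equivalent to $N^*<q$.

\begin{lemma}\label{le:U}
Every $U\in\mathcal C_N$ is $C^1$, with $U'$ bounded and $U'(0)=0$. Moreover, for a constant $c_N$ depending only on $N$,
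\begin{equation}\label{eq:U}
U'(r)-U'(a)\leq c_N\,(r/a)^{1/N}\big(U'(2r)-U'(r)\big),\qquad\forall\, 0<a<r.
\end{equation}
\end{lemma}
\begin{proof}
We have $U'=\int V_b\,\zeta(b)\,\d b$, where $V_b(r):=b-r^{-1/N}/N^*$ if $r^{-1/N}<b$ and $V_b(r):=0$ otherwise. This gives the first claim and reduces \eqref{eq:U} to the same inequality for $V_b$. If $r^{-1/N}\geq b$, the left hand side is $0$. Otherwise
\[
V_b(2r)-V_b(r)=(1-2^{-1/N})\,r^{-1/N}/N^*,\qquad V_b(r)-V_b(a)\leq a^{-1/N}.
\]
The last bound is clear if $a^{-1/N}<b$, and follows from $V_b\leq b$ if $a^{-1/N}\geq b$.
\end{proof}

In Sections \ref{se:bal}--\ref{se:leave} we assume that \emph{$N>p$ and that $({\rm V}_N)$ and $({\rm P}_p)$ hold}. The exponent $p_0$ is that of Theorem \ref{thm:KZ}. The constants $C,C_1,C_2,\dots\geq1$ depend only on $p,N$ and on the constants in these two conditions; in particular they do not depend on $U$.

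\subsection{A balancing argument}\label{se:bal}

Suppose that each particle of a population may be placed anywhere in a set of its own. The next lemma says that one arrangement minimizes all the energies simultaneously, and that in this arrangement each particle sits where the density is lowest. In the discrete setting this is a well known principle, see \cite{Fujishige80}.

\begin{lemma}\label{le:bal}
Let $Y$ be a Polish space, $P$ a probability measure on $Y$, and $\Gamma\subset Y\times X$ a closed set such that $\Gamma\cap(K\times X)$ is compact for every compact $K\subset Y$. Call admissible any probability measure on $\Gamma$ with first marginal $P$, and assume that one of them has second marginal with bounded density.

Then there is an admissible $\ppi$, with second marginal $\sigma=\rho\mm$, having the following property. If $\ppi'$ is admissible with second marginal $\sigma'\ll\mm$, then $\sigma\prec\sigma'$ and, for $P$-a.e.\ $\omega$, the disintegrations satisfy
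\begin{equation}\label{eq:bal}
\rho(z)\leq\rho(z')\qquad\text{for }\ppi_\omega\times\ppi'_\omega\text{-a.e. }(z,z').
\end{equation}
\end{lemma}
\begin{proof}
The admissible measures form a tight and weakly closed set. Choose $\ppi$ whose second marginal minimizes the functional associated to $U(r)=r^2$. Then $\sigma=\rho\mm$ with $\rho\in L^2(\mm)$.

Given $\ppi'$ with $\sigma'=\rho'\mm$, let $\d\Pi(\omega,z,z'):=\d\ppi_\omega(z)\,\d\ppi'_\omega(z')\,\d P(\omega)$ and
\[
G:=\{\rho(z)>\rho(z'),\ \rho'(z')\leq k\},\qquad k\in\N.
\]
For $\eps\in(0,1)$ the measure $\ppi+\eps(\omega,z')_\sharp(\Pi|_G)-\eps(\omega,z)_\sharp(\Pi|_G)$ is admissible. Its second marginal has density $\rho+\eps(h'-h)$, where $0\leq h\leq\rho$ and $0\leq h'\leq\min\{k,\rho'\}$ belong to $L^2(\mm)$. By minimality
\[
0\leq\int\rho\,(h'-h)\,\d\mm=\int_G\big(\rho(z')-\rho(z)\big)\,\d\Pi.
\]
Hence $\Pi(G)=0$ for every $k$, which is \eqref{eq:bal}. For $a>0$ and $E:=\{\rho>a\}$ we deduce $\sigma(E)\leq\sigma'(E)$, and therefore
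\[
\E_a(\sigma)=\sigma(E)-a\mm(E)\leq\sigma'(E)-a\mm(E)\leq\E_a(\sigma').\qedhere
\]
\end{proof}

We apply the lemma twice. The estimate \eqref{eq:flux} below can be viewed as a weighted form of Loeper's bound of the $H^{-1}$ norm by $W_2$ \cite{Loeper06}.

\begin{proposition}\label{prop:two}
Let $\mu_0,\mu_1\in\D$ and $W:=W_q(\mu_0,\mu_1)$. Then the following hold.
\begin{itemize}
\item[i)] There is $\nu\in\D$ with $\nu\prec\mu_i$ and $W_q(\mu_i,\nu)\leq W$ for $i=0,1$.
\item[ii)] There is $\sigma\in\D$ with $\sigma\prec\frac12(\mu_0+\mu_1)$ and $W_q(\mu_i,\sigma)\leq C_1W$ for $i=0,1$, such that for every bounded Lipschitz $f$
\begin{equation}\label{eq:flux}
\Big|\int f\,\d(\mu_1-\mu_0)\Big|\leq C_1W\,\|\lip(f)\|_{L^p(\sigma)}.
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
Let $\ggamma$ be an optimal plan from $\mu_0$ to $\mu_1$.

\noindent{\bf (i)} Apply Lemma \ref{le:bal} with $Y=X^2$, $P=\ggamma$ and $\Gamma=\{(x_0,x_1,z):z\in\{x_0,x_1\}\}$. Both choices $z=x_0$ and $z=x_1$ are admissible, and $\sfd(x_i,z)\leq\sfd(x_0,x_1)$ on $\Gamma$.

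\noindent{\bf (ii)} Let $Y=X^2\times\{0,1\}\times\{0,1,2,\dots\}$, with points $\omega=(x_0,x_1,i,j)$. Let $P$ be the product of $\ggamma$ and of the measure giving mass $2^{-j-2}$ to $(i,j)$. Put
\[
w:=x_i,\qquad R:=2^{1-j}\lambda\,\sfd(x_0,x_1),\qquad\Gamma:=\{(\omega,z):\sfd(w,z)\leq R\}.
\]
The choice $z=w$ is admissible and has second marginal $\frac12(\mu_0+\mu_1)$. As $X$ is proper, Lemma \ref{le:bal} applies and gives $\ppi$ and $\sigma=\rho\mm\prec\frac12(\mu_0+\mu_1)$. By the definition of $\Gamma$, the distance of $\sigma$ from $\mu_0$ and $\mu_1$ is at most $(1+2\lambda)W$.

Now let $\ppi'_\omega$ be the normalized restriction of $\mm$ to $B_R(w)$ if $R>0$, and $\delta_w$ if $R=0$. The second marginal of $\ppi'$ is absolutely continuous. Thus by \eqref{eq:bal}, for $\ppi$-a.e.\ $(\omega,z)$ with $R>0$ we have $\rho\geq\rho(z)>0$ $\mm$-a.e.\ on $B_R(w)$. With $g:=\lip(f)$, this and \eqref{eq:offcenter} give
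\[
A_{p_0}g(w,R)\leq\rho(z)^{-1/p}A_{p_0}(g\rho^{1/p})(w,R)\leq C\rho(z)^{-1/p}M_{p_0}(g\rho^{1/p})(z).
\]
Since $z$ has law $\rho\mm$ and $p_0<p$, it follows that
\[
\int_{\{R>0\}}\big(A_{p_0}g(w,R)\big)^p\,\d P\leq C\int\big(M_{p_0}(g\rho^{1/p})\big)^p\,\d\mm\leq C\int g^p\,\d\sigma.
\]
On the other hand, integrating \eqref{eq:chain} with respect to $\ggamma$ we get
\[
\Big|\int f\,\d(\mu_1-\mu_0)\Big|\leq C\int_{\{R>0\}}\sfd(x_0,x_1)\,A_{p_0}g(w,R)\,\d P,
\]
and \eqref{eq:flux} follows from H\"older's inequality.
\end{proof}

\subsection{Curves which do not raise the energies}

The following proof uses a gap filling procedure in the style of Semmes' proof that Poincar\'e inequalities imply quasiconvexity (see the appendix of \cite{Cheeger99}, and also \cite{ErikssonBique19}), here performed in the space of measures.

\begin{proposition}\label{prop:connect}
Any $\mu_0,\mu_1\in\D$ are joined by a curve $(\mu_t)_{t\in[0,1]}\subset\D$ which is $C_2W_q(\mu_0,\mu_1)$-Lipschitz for $W_q$ and satisfies
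\[
\U(\mu_t)\leq\max\{\U(\mu_0),\U(\mu_1)\}\qquad\text{for every $t$ and every energy $U$.}
\]
\end{proposition}
\begin{proof}
Let $\K$ be the set of $\nu\in\probq$ such that $\U(\nu)\leq\max\{\U(\mu_0),\U(\mu_1)\}$ for every energy. It is convex, $W_q$-closed and contained in $\D$. Also, if $\nu'\in\probq$ and $\nu'\prec\nu\in\K$, then $\nu'\in\K$.

Given $\nu_0,\nu_1\in\K$, let $\sigma$ be associated to them by Proposition \ref{prop:two}$(ii)$, so that $\sigma\in\K$. Put $\eps:=(3C_1)^{-q}$ and $\nu_i':=(1-\eps)\nu_i+\eps\sigma$. By the convexity of $W_q^q$,
\begin{equation}\label{eq:gap}
W_q(\nu_i,\nu'_i)\leq\eps^{1/q}W_q(\nu_i,\sigma)\leq\tfrac13W_q(\nu_0,\nu_1),\qquad i=0,1.
\end{equation}
Every measure of the segment from $\nu_0'$ to $\nu_1'$ lies in $\K$ and is at least $\eps\sigma$, while $\nu_1'-\nu_0'=(1-\eps)(\nu_1-\nu_0)$. By \eqref{eq:flux} and Lemma \ref{le:kuwada}, this segment is $C_1\eps^{-1/p}W_q(\nu_0,\nu_1)$-Lipschitz.

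We now define the curve in stages, with $W:=W_q(\mu_0,\mu_1)$ and $C_2:=3C_1\eps^{-1/p}$. At stage $0$ it is defined only at $0$ and $1$. Suppose that at stage $k$ it is defined, with values in $\K$, outside $2^k$ open intervals of length $3^{-k}$. Suppose also that its values $\nu_0,\nu_1$ at the ends of each of these intervals are at distance at most $3^{-k}W$. On the closed middle third of such an interval we insert the segment from $\nu_0'$ to $\nu_1'$, affinely parametrized. The new piece is $C_2W$-Lipschitz, and by \eqref{eq:gap} the inductive assumption holds at stage $k+1$.

By the triangle inequality, at each stage the curve is $C_2W$-Lipschitz on its whole domain. The union of the domains is dense in $[0,1]$ and $\K$ is complete, so the curve extends to $[0,1]$ with values in $\K$.
\end{proof}

\subsection{An HWI inequality}

We start with an estimate of Sobolev type, in which the weight $a^{-1/N}$ matches the exponent in $({\rm V}_N)$.

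\begin{lemma}\label{le:sobolev}
Let $\eeta$ be a finite measure on $X\times X\times(0,1)$, with coordinates $(x,y,a)$, such that $x_\sharp\eeta\leq\mm$ and $(y,a)_\sharp\eeta\leq\mm\times\mathcal L^1$. Let $f$ be continuous with upper gradient $g\in L^p(\mm)$. Then, writing $\sfd$ for $\sfd(x,y)$,
\[
\int a^{-1/N}|f(x)-f(y)|\,\d\eeta\leq C\,\|g\|_{L^p(\mm)}\|\sfd\|_{L^q(\eeta)}.
\]
\end{lemma}
\begin{proof}
Restricting $\eeta$ and using monotone convergence, we can assume that $0<\sfd\leq d_0$ $\eeta$-a.e.\ for some $d_0<\infty$. Put $G:=M_{p_0}g$, so that $\|G\|_{L^p}\leq C\|g\|_{L^p}$. By \eqref{eq:chain} it is enough to bound the integrals of $a^{-1/N}S_x$ and $a^{-1/N}S_y$, where $S_w:=\sum_jR_jA_{p_0}g(w,R_j)$.

Since $S_y\leq4\lambda\,\sfd\,G(y)$, we have
\[
\int a^{-1/N}S_y\,\d\eeta\leq4\lambda\,\|\sfd\|_{L^q(\eeta)}\|G\|_{L^p(\mm)}\Big(\int_0^1a^{-p/N}\,\d a\Big)^{1/p},
\]
and the last integral is finite because $N>p$. The rest of the proof concerns $S_x$.

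\noindent{\bf Step 1: an estimate on a single ball.} Fix $q_0\in(N^*,q)$ and define $h\geq0$ by $x_\sharp(\sfd^{q_0}\eeta)=h^{q_0}\mm$. For $\varphi\geq0$, H\"older's inequality and $x_\sharp\eeta\leq\mm$ give
\[
\int\varphi\,h^{q_0}\,\d\mm\leq\|\varphi\|_{L^{q/(q-q_0)}(\mm)}\|\sfd\|_{L^q(\eeta)}^{q_0},
\]
so that $\|h\|_{L^q(\mm)}\leq\|\sfd\|_{L^q(\eeta)}$. We claim that for every ball $B=B_r(\bar x)$
\begin{equation}\label{eq:ball}
\int_{\{x\in B\}}a^{-1/N}\min\{\sfd,r\}\,\d\eeta\leq C\,\mm(B)\,\bar h,\qquad\text{where }\bar h:=A_{q_0}h(\bar x,r).
\end{equation}
For $i\in\Z$ let $E_i:=\{x\in B,\ 2^{i-1}<\sfd\leq2^i\}$, $e_i:=\eeta(E_i)$ and $v_i:=\mm(B_{r+2^i}(\bar x))$. On $E_i$ we have $y\in B_{r+2^i}(\bar x)$. Hence the measure $a_\sharp(\eeta|_{E_i})$ has mass $e_i$ and density at most $v_i$, and so
\[
\int_{E_i}a^{-1/N}\,\d\eeta\leq v_i\int_0^{e_i/v_i}a^{-1/N}\,\d a=N^*\,v_i^{1/N}e_i^{1/N^*}.
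\]
By $({\rm V}_N)$ we have $\min\{2^i,r\}\,v_i^{1/N}\leq C\,2^i\,\mm(B)^{1/N}$. The bound $x_\sharp\eeta\leq\mm$ and Chebyshev's inequality give $e_i\leq\mm(B)\min\{1,(2^{1-i}\bar h)^{q_0}\}$. Thus the left hand side of \eqref{eq:ball} is at most
\[
C\,\mm(B)\sum_{i\in\Z}2^i\min\big\{1,(2^{1-i}\bar h)^{q_0/N^*}\big\},
\]
and the claim follows because $q_0/N^*>1$.

\noindent{\bf Step 2: a covering argument.} For $\tau>0$ let $r_\tau(x)$ be the supremum of the radii $r\leq2\lambda d_0$ such that $A_{p_0}g(x,r)>\tau$, and $0$ if there are none. Summing a geometric series we get
\begin{equation}\label{eq:layers}
S_x=\int_0^\infty\sum_jR_j\,\chi_{\{A_{p_0}g(x,R_j)>\tau\}}\,\d\tau\leq2\int_0^\infty\min\{2\lambda\sfd,r_\tau(x)\}\,\d\tau.
\end{equation}
Fix $\tau$. For each $x$ with $r_\tau(x)>0$ choose $r(x)\in(r_\tau(x)/2,r_\tau(x)]$ with $A_{p_0}g(x,r(x))>\tau$. By Vitali's covering lemma there is a countable disjoint subfamily of balls $B_n=B_{r_n}(x_n)$, $r_n=r(x_n)$, such that each $B_{r(x)}(x)$ meets some $B_n$ with $r_n\geq r(x)/2$. For this $n$ we have $x\in B_{3r_n}(x_n)$ and $r_\tau(x)\leq4r_n$. Applying \eqref{eq:ball} to the balls $B_{3r_n}(x_n)$, and then doubling and \eqref{eq:offcenter}, we obtain
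\[
\int a^{-1/N}\min\{2\lambda\sfd,r_\tau(x)\}\,\d\eeta\leq C\sum_n\int_{B_n}M_{q_0}h\,\d\mm\leq C\int_{\{CG>\tau\}}M_{q_0}h\,\d\mm.
\]
In the last step we used that $CG>\tau$ on each $B_n$, again by \eqref{eq:offcenter}. Integrating in $\tau$ and recalling \eqref{eq:layers} and $q_0<q$, we conclude that
\[
\int a^{-1/N}S_x\,\d\eeta\leq C\int G\,M_{q_0}h\,\d\mm\leq C\,\|g\|_{L^p(\mm)}\|h\|_{L^q(\mm)}.\qedhere
\]
\end{proof}

We now apply the lemma to each dyadic range of a density, as in Maz'ya's truncation method (see \cite{HK00}).

\begin{proposition}\label{prop:hwi}
Let $U\in\mathcal C_N$ and $\nu=\rho\mm\in\D$, and assume that $U'(\rho)$ coincides $\mm$-a.e.\ with a Lipschitz function $f$. Then
\[
\U(\nu)-\U(\mu)\leq C_3\,W_q(\nu,\mu)\,\big\||D^-f|\big\|_{L^p(\nu)},\qquad\forall\mu\in\D.
\]
\end{proposition}
\begin{proof}
For $r,r'\geq0$ we have
\begin{equation}\label{eq:kinetic}
U(r)-U(r')\leq r\,U'(r)-\int_0^{r'}U'(\max\{a,r\})\,\d a.
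\end{equation}
This is the tangent line inequality if $r'\leq r$, and an identity if $r'>r$. Write $\mu=\rho'\mm$. Let $\eeta$ be the law of $(x,y,a)$, where $(x,y)$ is distributed according to an optimal plan from $\nu$ to $\mu$ and, given $(x,y)$, the variable $a$ is uniform in $(0,\rho'(y))$. Then $(y,a)_\sharp\eeta$ is the restriction of $\mm\times\mathcal L^1$ to $\{0<a<\rho'(y)\}$. Integrating \eqref{eq:kinetic} we get
\[
\U(\nu)-\U(\mu)\leq\int I\,\d\eeta,\qquad I:=U'(\rho(x))-U'(\max\{a,\rho(y)\}).
\]
Outside the union of the disjoint sets
\[
E_k:=\{2^k\leq\rho(x)<2^{k+1},\ a<\rho(x)\},\qquad k\in\Z,
\]
we have $I\leq0$. Let $f_k$ be the truncation of $f$ between $U'(2^{k-1})$ and $U'(2^{k+1})$. We claim that
\begin{equation}\label{eq:I}
I\leq C\,(2^{k+1}/a)^{1/N}\,|f_k(x)-f_k(y)|\qquad\eeta\text{-a.e. on }E_k.
\end{equation}
The laws of $x$ and $y$ are absolutely continuous, so we can assume that $f=U'(\rho)$ at both points. In particular $f_k(x)=f(x)$. Put $r:=2^{k-1}$. If $\rho(y)\geq r$, then $f_k(y)\leq f(y)$ and $I\leq f_k(x)-f_k(y)$. If $\rho(y)<r$, then $f_k(y)=U'(r)$, and therefore
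\[
I\leq f_k(x)-f_k(y)+U'(r)-U'(a),\qquad f_k(x)-f_k(y)\geq U'(2r)-U'(r).
\]
The term $U'(r)-U'(a)$ is non-positive for $a\geq r$ and is controlled by \eqref{eq:U} for $a<r$. This proves \eqref{eq:I}.

Let $g_k$ be the upper gradient of $f_k$ given by \eqref{eq:trunc}. It vanishes $\mm$-a.e.\ outside $\{2^{k-1}<\rho<2^{k+1}\}$, hence
\begin{equation}\label{eq:gk}
\sum_k2^k\int g_k^p\,\d\mm\leq4\int|D^-f|^p\,\d\nu.
\end{equation}
The measure $2^{-k-1}(x,y,2^{-k-1}a)_\sharp(\eeta|_{E_k})$ satisfies the assumptions of Lemma \ref{le:sobolev}. Together with \eqref{eq:I}, this yields
\[
\int_{E_k}I\,\d\eeta\leq C\Big(2^k\int g_k^p\,\d\mm\Big)^{1/p}\Big(\int_{E_k}\sfd^q(x,y)\,\d\eeta\Big)^{1/q}.
\]
We conclude by summing over $k$ and using H\"older's inequality and \eqref{eq:gk}.
\end{proof}

\subsection{Leaving an endpoint}\label{se:leave}

To use Proposition \ref{prop:hwi} we need a measure for which $U'(\rho)$ is Lipschitz. We produce it by one step of the minimizing movement scheme \cite{JKO98}, and estimate the slope as one does for a Kantorovich potential \cite{AGS14}.

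\begin{proposition}\label{prop:leave}
Let $\mu_0,\mu_1\in\D$, $W:=W_q(\mu_0,\mu_1)$ and $s\in(0,1]$. Then there is $\nu\in\D$ such that $\nu\prec\mu_0$, $W_q(\mu_0,\nu)\leq C_4\,sW$ and
\begin{equation}\label{eq:leave}
\U(\nu)\leq(1-s)\,\U(\mu_0)+s\,\U(\mu_1),\qquad\forall U\in\mathcal C_N.
\end{equation}
\end{proposition}
\begin{proof}
Put $C_4:=1+2qC_3$ and $r:=C_4sW$. If $r\geq W$, the measure given by Proposition \ref{prop:two}$(i)$ has the required properties. Thus assume $0<r<W$, and consider the convex and weakly compact set
\[
\K:=\{\nu\in\probq\ :\ \nu\prec\mu_0,\ W_q(\mu_0,\nu)\leq r\}\subset\D.
\]
In the first three steps we fix $U\in\mathcal C_N$ and a minimizer $\nu=\rho\mm$ of $\U$ on $\K$, and we show that it satisfies \eqref{eq:leave} for this $U$.

\noindent{\bf Step 1: a Lagrange multiplier.} The function
\[
\phi(e):=\inf\{\U(\nu')\ :\ \nu'\in\D,\ W_q^q(\mu_0,\nu')\leq e\}
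\]
is finite, convex and non-increasing on $[0,\infty)$. By Proposition \ref{prop:two}$(i)$ applied to $\mu_0$ and $\nu'$, each competitor for $\phi(r^q)$ can be replaced by an element of $\K$ without raising $\U$. Hence $\phi(r^q)=\U(\nu)$. If $-\kappa\leq0$ is a subgradient of $\phi$ at $r^q$, we get
\begin{equation}\label{eq:lagrange}
\U(\nu')+\kappa W_q^q(\mu_0,\nu')\geq\U(\nu)+\kappa r^q\geq\U(\nu)+\kappa W_q^q(\mu_0,\nu),\qquad\forall\nu'\in\D.
\end{equation}
The choice $\nu'=\mu_0$ gives
\begin{equation}\label{eq:kappa}
\kappa r^q\leq\U(\mu_0)-\U(\nu).
\end{equation}

\noindent{\bf Step 2: regularity of the minimizer.} Let $\bar f:=U'(\rho)$ and let $\ggamma$ be an optimal plan from $\mu_0$ to $\nu$. We claim that
\begin{equation}\label{eq:EL}
\bar f(z)+\kappa\,\sfd^q(x,z)\leq\bar f(z')+\kappa\,\sfd^q(x,z')\qquad\text{for }\ggamma\times\mm\text{-a.e. }(x,z,z').
\end{equation}
If not, for some ball $B$ the restriction $\Pi$ of $\ggamma\times\mm(B)^{-1}\mm|_B$ to the set where \eqref{eq:EL} fails is non-zero. For $\eps\in(0,1)$, the measure
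\[
\ggamma_\eps:=\ggamma+\eps(x,z')_\sharp\Pi-\eps(x,z)_\sharp\Pi
\]
is a plan from $\mu_0$ to some $\nu_\eps\in\D$. As $U'$ is bounded and continuous, the right derivative of $\U(\nu_\eps)+\kappa\int\sfd^q\,\d\ggamma_\eps$ at $\eps=0$ is
\[
\int\big(\bar f(z')+\kappa\,\sfd^q(x,z')-\bar f(z)-\kappa\,\sfd^q(x,z)\big)\,\d\Pi<0,
\]
contradicting \eqref{eq:lagrange}.

Let $S$ be the set of pairs $(x,c)\in X\times[0,\infty)$ such that $c-\kappa\,\sfd^q(x,\cdot)\leq\bar f$ $\mm$-a.e., and define
\[
f:=\sup_{(x,c)\in S}\big(c-\kappa\,\sfd^q(x,\cdot)\big)_+.
\]
Since balls have positive measure, $c\leq\sup U'$ on $S$. Thus the functions in the supremum are equi-Lipschitz, and $f$ is Lipschitz. The supremum can be restricted to a countable dense subset of $S$, hence $0\leq f\leq\bar f$ $\mm$-a.e. By \eqref{eq:EL}, for $\ggamma$-a.e.\ $(x,z)$ the pair $(x,\bar f(z)+\kappa\,\sfd^q(x,z))$ is in $S$, so that
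\begin{equation}\label{eq:touch}
f(z')\geq\bar f(z)+\kappa\,\sfd^q(x,z)-\kappa\,\sfd^q(x,z'),\qquad\forall z'\in X.
\end{equation}
Taking $z'=z$ we see that $f=\bar f$ $\mm$-a.e.\ on $\{\rho>0\}$. The same is true on $\{\rho=0\}$, where $\bar f=0$. Letting $z'\to z$ in \eqref{eq:touch} we then obtain $|D^-f|(z)\leq q\kappa\,\sfd^{q-1}(x,z)$ for $\ggamma$-a.e.\ $(x,z)$. Since $(q-1)p=q$, this gives
\begin{equation}\label{eq:slope}
\big\||D^-f|\big\|_{L^p(\nu)}\leq q\,\kappa\,r^{q-1}.
\end{equation}

\noindent{\bf Step 3: the decrease of the energy.} We have $W_q(\nu,\mu_1)\leq r+W\leq2W$. Proposition \ref{prop:hwi}, \eqref{eq:slope} and \eqref{eq:kappa} give
\[
\U(\nu)-\U(\mu_1)\leq2qC_3\frac Wr\big(\U(\mu_0)-\U(\nu)\big).
\]
Adding $\U(\mu_0)-\U(\nu)\geq0$ to both sides and using $r<W$, we get
\[
\U(\mu_0)-\U(\mu_1)\leq\frac{C_4W}r\big(\U(\mu_0)-\U(\nu)\big)=\frac1s\big(\U(\mu_0)-\U(\nu)\big),
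\]
which is \eqref{eq:leave} for the given $U$.

\noindent{\bf Step 4: one measure for all the energies.} Put $F(\nu,U):=\U(\nu)-(1-s)\,\U(\mu_0)-s\,\U(\mu_1)$. This is a real valued function on $\K\times\mathcal C_N$, convex and weakly lower semicontinuous in $\nu$ and linear in $U$. Given $U^1,\dots,U^n\in\mathcal C_N$, the minimax theorem \cite{Sion58} on the product of $\K$ and of the standard simplex gives
\[
\min_{\nu\in\K}\max_iF(\nu,U^i)=\sup_\theta\min_{\nu\in\K}F\Big(\nu,\sum_i\theta_iU^i\Big)\leq0,
\]
the inequality being a consequence of Step 3. Hence the compact sets $\{\nu\in\K:F(\nu,U)\leq0\}$, $U\in\mathcal C_N$, have the finite intersection property, and thus a common point.
\end{proof}

\subsection{Main theorem}

We now drop the standing assumptions of the last four subsections. By \emph{uniform measure} we mean the normalized restriction of $\mm$ to a bounded Borel set of positive measure.

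\begin{theorem}\label{thm:main}
Let $(X,\sfd,\mm)$ be a metric measure space, $p,q\in(1,\infty)$ conjugate exponents and $N\in(p,\infty)$. Then the following are equivalent.
\begin{itemize}
\item[i)] The space satisfies $({\rm V}_N)$ and $({\rm P}_p)$.
\item[ii)] The space satisfies $\CD_q^\Lambda(0,N)$ for some $\Lambda\geq1$.
\item[iii)] For some $\Lambda\geq1$, any two uniform measures are joined by a curve satisfying \eqref{eq:speed} and \eqref{eq:conv}.
\end{itemize}
In each implication, the constants in the conclusion depend only on $p,N$ and on the constants in the assumption.
\end{theorem}
\begin{proof}
The implication $(ii)\Rightarrow(iii)$ is obvious.

\noindent{$\mathbf{(i)\Rightarrow(ii)}$} Assume at first that $\mu_0,\mu_1\in\D$, and put $W:=W_q(\mu_0,\mu_1)$ and $\Lambda:=6C_2C_4$. Let $\nu_0$ be given by Proposition \ref{prop:two}$(i)$, and for $k\geq1$ let $\nu_k$ be given by Proposition \ref{prop:leave} with $s=2^{-k}$. For $U\in\mathcal C_N$ put $\delta:=(\U(\mu_0)-\U(\mu_1))_+$. Recalling that $\nu_k\prec\mu_0$, for every $k\geq0$ we have
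\[
W_q(\mu_0,\nu_k)\leq C_42^{-k}W,\qquad\U(\nu_k)\leq\U(\mu_0)-2^{-k}\delta.
\]
On $[2^{-k-2},2^{-k-1}]$ let $(\mu_t)$ be the curve from $\nu_{k+1}$ to $\nu_k$ given by Proposition \ref{prop:connect}, affinely reparametrized. It does not depend on $U$, and its Lipschitz constant is at most
\[
2^{k+2}\,C_2\,C_4\,(2^{-k}+2^{-k-1})\,W=\Lambda W.
\]
For $t$ in this interval we have
\[
\U(\mu_t)\leq\U(\mu_0)-2^{-k-1}\delta\leq\U(\mu_0)-t\delta\leq(1-t)\,\U(\mu_0)+t\,\U(\mu_1).
\]
As $\nu_k\to\mu_0$, we have defined on $[0,\frac12]$ a $\Lambda W$-Lipschitz curve from $\mu_0$ to $\nu_0$. Exchanging the roles of $\mu_0,\mu_1$ and keeping the same $\nu_0$, we define it on $[\frac12,1]$. Then \eqref{eq:speed} holds, and \eqref{eq:conv} holds on $\mathcal C_N$ and hence on $\DC_N$.

We pass to general endpoints. Any $\mu\in\probq$ is the $W_q$-limit of measures $\mu^n\in\D$ such that $\varlimsup_n\U_b(\mu^n)\leq\U_b(\mu)$ for every $b$. To see this, fix $o\in X$ and move to $o$ the mass that $\mu$ gives to $X\setminus B_n(o)$. The resulting measures $\tilde\mu^n$ converge to $\mu$ for $W_q$, and
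\[
\U_b(\tilde\mu^n)\leq\U_b(\mu)+b\,\mu(X\setminus B_n(o)).
\]
Let $(A_j)$ be a Voronoi partition associated to a maximal $\frac1n$-separated set. The cells have positive measure and diameter at most $2/n$, and only finitely many of them meet $B_n(o)$. Thus
\[
\mu^n:=\sum_j\frac{\tilde\mu^n(A_j)}{\mm(A_j)}\,\mm|_{A_j}
\]
belongs to $\D$, is at distance at most $2/n$ from $\tilde\mu^n$, and satisfies $\mu^n\prec\tilde\mu^n$.

Approximate $\mu_0,\mu_1$ in this way, and let $(\mu_t^n)$ be the curves constructed above. They lie in a $W_q$-bounded set, so along a subsequence $\mu_t^n$ converges weakly to some $\mu_t$ for every rational $t$. By lower semicontinuity, at rational times \eqref{eq:speed} holds, and so does \eqref{eq:conv} for every $U_b$. The curve extends by continuity to $[0,1]$, and both properties persist. As seen in Section \ref{se:def}, this gives \eqref{eq:conv} on all of $\DC_N$.

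\noindent{$\mathbf{(iii)\Rightarrow(i)}$} We start with $({\rm V}_N)$. Fix $x\in X$ and put $\omega(r):=\mm(B_r(x))^{1/N}/r$. Given $r<R_0$, choose $R\in[r,R_0]$ with $\omega\leq2\omega(R)$ on $[r,R_0]$. Let $K>1$, to be chosen later, and put
\[
t:=\frac r{KR},\qquad b:=R\,\omega(R).
\]
Let $\mu_0,\mu_1$ be the uniform measures on $B_{tR}(x)$ and $B_R(x)$, let $\mu_t$ be the point at time $t$ of the curve joining them, and let $\rho_t$ be its density, with the convention of \eqref{eq:Ub}. As $\U_b(\mu_0)\leq b$ and $\U_b(\mu_1)=0$, from \eqref{eq:conv} and \eqref{eq:Ub} we get
\begin{equation}\label{eq:lower}
\int\min\{\rho_t^{-1/N},b\}\,\d\mu_t\geq tb=\frac{r\,\omega(R)}K.
\end{equation}
By H\"older's inequality, the contribution of $B_r(x)$ to this integral is at most $r\,\omega(r)$. By \eqref{eq:speed} we have $W_q(\delta_x,\mu_t)\leq tR+2\Lambda tR\leq3\Lambda r/K$. Thus for $j\geq0$ the annulus $B_{2^{j+1}r}(x)\setminus B_{2^jr}(x)$ has $\mu_t$-mass $e_j\leq(3\Lambda/(2^jK))^q$. Its contribution to the integral is at most
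\[
e_j^{1/N^*}\,\mm\big(B_{\min\{2^{j+1}r,R\}}(x)\big)^{1/N}\leq e_j^{1/N^*}\,2^{j+2}\,r\,\omega(R).
\]
Here we used H\"older's inequality if $2^{j+1}r\leq R$, and the bound $b\,e_j\leq b\,e_j^{1/N^*}$ otherwise. Hence \eqref{eq:lower} gives
\[
\frac{\omega(R)}K\leq\omega(r)+4\,\omega(R)\Big(\frac{3\Lambda}K\Big)^{q/N^*}\sum_{j\geq0}2^{j(1-q/N^*)}.
\]
Since $q/N^*>1$, we can choose $K=K(\Lambda,p,N)$ so that the last term is at most $\omega(R)/(2K)$. Then $\omega(R_0)\leq2\omega(R)\leq4K\omega(r)$, which is $({\rm V}_N)$.

We turn to $({\rm P}_p)$, which we deduce from a bound on the densities as in \cite{Rajala12}. Let $B=B_r(x)$ and $B':=B_{5\Lambda r}(x)$. Let $g$ be an upper gradient of $f$ and $c$ a median of $f$ on $B$. For $\tau>0$ put
\[
E:=B\cap\{f\geq c+\tau\},\qquad F:=B\cap\{f\leq c\},
\]
so that $\mm(E)\leq\mm(F)$. Assume $\mm(E)>0$, and let $(\mu_t)$ be the curve joining the uniform measures on $E$ and $F$. For $b:=\mm(E)^{1/N}$ the functional $\U_b$ vanishes at both endpoints, hence along the whole curve. This means that $\mu_t\leq\mm/\mm(E)$ for every $t$.

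The curve is $2\Lambda r$-Lipschitz. Let $\ppi$ be given by the superposition principle. By Chebyshev's inequality, the set $\mathcal G$ of curves from $E$ to $F$ with length at most $4\Lambda r$ has $\ppi(\mathcal G)\geq\frac12$. These curves stay in $B'$, and therefore
\[
\frac\tau2\leq\int_{\mathcal G}\int_0^1g(\gamma_t)|\dot\gamma_t|\,\d t\,\d\ppi\leq2\Lambda r\Big(\frac1{\mm(E)}\int_{B'}g^p\,\d\mm\Big)^{1/p}.
\]
In other words,
\[
\frac{\mm(E)}{\mm(B)}\leq\Big(\frac T\tau\Big)^p,\qquad\text{where}\quad T:=4\Lambda r\Big(\frac1{\mm(B)}\int_{B'}g^p\,\d\mm\Big)^{1/p}.
\]
The same argument applies to $-f$. Hence
\[
\dashint_B|f-f_B|\,\d\mm\leq2\dashint_B|f-c|\,\d\mm\leq4\int_0^\infty\min\{1,(T/\tau)^p\}\,\d\tau=4qT.
\]
By $({\rm V}_N)$, the ratio $\mm(B')/\mm(B)$ is bounded in terms of $\Lambda,p,N$, and $({\rm P}_p)$ follows.
\end{proof}

\begin{remark}[Boltzmann and R\'enyi entropies]\label{re:entropy}
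Under the conditions of the theorem, \eqref{eq:conv} also holds for those $U$ which satisfy all the requirements for $\DC_N$ except $U'(0)>-\infty$, such as $r\log r$ and $-r^{1-1/N}$. Indeed, the convexity of $\psi$ gives $U(r)\geq-c\,(r+r^{1-1/N})$ for some $c$. For $\mu\in\probq$ and $o\in X$ we have
\[
\int\rho^{1-1/N}\,\d\mm\leq\Big(\int(1+\sfd(o,\cdot))^q\,\d\mu\Big)^{1/N^*}\Big(\int(1+\sfd(o,\cdot))^{-q(N-1)}\,\d\mm\Big)^{1/N},
\]
which is finite by $({\rm V}_N)$ because $q(N-1)>N$. Hence $\U$ is well defined on $\probq$. It is then sufficient to apply \eqref{eq:conv} to $\max\{U(r),-kr\}\in\DC_N$ and to let $k\to\infty$.
\end{remark}

\subsection{Some consequences}

Both $({\rm V}_N)$ and $\CD_q^\Lambda(0,N)$ become weaker as $N$ increases. Thus if we do not keep track of the dimension, the restriction $N>p$ disappears.

\begin{corollary}\label{cor:PI}
A metric measure space is doubling and satisfies $({\rm P}_p)$ if and only if it satisfies $\CD_q^\Lambda(0,N)$ for some $\Lambda,N<\infty$.
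\end{corollary}

The next statement is immediate from Theorem \ref{thm:main}, because $({\rm V}_N)$ and $({\rm P}_p)$ have the same invariance. It is not apparent from Definition \ref{def:cd}, since a change of $\mm$ alters each of the functionals in \eqref{eq:conv}.

\begin{corollary}[Invariance]
Let $N>p$ and assume that $(X,\sfd,\mm)$ satisfies $\CD_q^\Lambda(0,N)$. Let $\sfd'$ be a distance and $\mm'$ a measure with $L^{-1}\sfd\leq\sfd'\leq L\sfd$ and $L^{-1}\mm\leq\mm'\leq L\mm$. Then $(X,\sfd',\mm')$ satisfies $\CD_q^{\Lambda'}(0,N)$, with $\Lambda'$ depending only on $\Lambda,L,p,N$.
\end{corollary}

Finally, the proof of $({\rm P}_p)$ in Theorem \ref{thm:main} only uses doubling and the bound on the densities. Together with Proposition \ref{prop:connect}, applied to the functionals $\E_a$, this characterizes the Poincar\'e inequality by transport under a congestion constraint.

\begin{corollary}
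A doubling space satisfies $({\rm P}_p)$ if and only if there is $\Lambda$ such that, for every $a>0$, any two measures in $\{\mu\in\probq:\mu\leq a\mm\}$ are joined within this set by a curve satisfying \eqref{eq:speed}.
\end{corollary}

\section{Two important examples}

We start with the heat equation. Let $M$ be a complete connected Riemannian manifold, $\mm$ a measure with smooth positive density and $\Delta_\mm$ the associated weighted Laplacian. The \emph{parabolic Harnack inequality} holds if there is $C_H$ such that, for every $x\in M$ and $r>0$, every positive solution of $\partial_tu=\Delta_\mm u$ on $(0,4r^2)\times B_{2r}(x)$ satisfies
\[
\sup_{(r^2,2r^2)\times B_r(x)}u\leq C_H\inf_{(3r^2,4r^2)\times B_r(x)}u.
\]
By the theorem of Grigor'yan \cite{Grigoryan91} and Saloff-Coste \cite{SaloffCoste92}, this is equivalent to doubling together with the $L^2$-Poincar\'e inequality on all balls. On complete doubling spaces the latter is equivalent to $({\rm P}_2)$, see \cite{HK00,Keith03}. Corollary \ref{cor:PI} then gives:

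\begin{proposition}[Harnack inequality]
The parabolic Harnack inequality holds on $(M,\sfd,\mm)$ if and only if $\CD_2^\Lambda(0,N)$ holds for some $\Lambda,N<\infty$.
\end{proposition}

Thus the Harnack inequality and non-negative $N$-Ricci curvature are described by the same convexity inequalities, the second corresponding to $\Lambda=1$.

\bigskip

We now turn to sub-Riemannian spaces. A Carnot group with a left invariant Carnot-Carath\'eodory distance and Haar measure satisfies $\mm(B_r(x))=c\,r^Q$, where $Q$ is the homogeneous dimension, and supports a $1$-Poincar\'e inequality. A compact connected sub-Riemannian manifold with a smooth positive measure is doubling and supports a $1$-Poincar\'e inequality. These facts go back to \cite{NSW85,Jerison86}; see also \cite[Section 11]{HK00} and \cite{Keith03} for the formulation with upper gradients. From Theorem \ref{thm:main} and Corollary \ref{cor:PI} we obtain:

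\begin{proposition}[Sub-Riemannian spaces]
The following hold.
\begin{itemize}
\item[i)] Let $N>2$. A Carnot group of homogeneous dimension $Q$ satisfies $\CD_2^\Lambda(0,N)$ for some $\Lambda$ if and only if $N\geq Q$. In particular, every non-commutative Carnot group satisfies $\CD_2^\Lambda(0,Q)$ for some $\Lambda$.
\item[ii)] Every compact connected sub-Riemannian manifold with a smooth positive measure satisfies $\CD_2^\Lambda(0,N)$ for some $\Lambda,N<\infty$.
\end{itemize}
\end{proposition}

This covers the Engel group and the structures of \cite{RizziZhang26}, on which every measure contraction property fails. For the first Heisenberg group the optimal $N$ is the Hausdorff dimension $4$, whereas the measure contraction property requires $N\geq5$ \cite{Juillet09}.

\end{document}
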